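\documentclass{amsart}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{outline}[thm]{Outline of the proof}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\bfa}{{\bf a}}
\newcommand{\bfe}{{\bf e}}

\begin{document}
\title{Irrational Thresholds on Fano Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Two real numbers measure how singular the anticanonical divisors of an $n$-dimensional Fano variety $V$ can be. The older one is Tian's invariant $\alpha(V)$ \cite{tian87}, which is the infimum of the log canonical thresholds of the effective $\Q$-divisors $D\sim_\Q-K_V$. The other is the stability threshold $\delta(V)$ of Fujita and Odaka \cite{fo}, which detects K-stability. Both are limits of rational numbers.

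In 1990 Tian asked whether the infimum defining $\alpha$ is attained \cite{tian90}, and Cheltsov and Shramov took up the problem for Fano varieties with klt singularities \cite{cs}. Birkar proved that it is attained, so that $\alpha$ is rational, when $\alpha\leq1$ \cite{birkar}. Liu, Xu and Zhuang proved that when $\delta<\frac{n+1}n$, the number $\delta$ is rational and every valuation computing it has a finitely generated graded ring \cite{lxz}. To our knowledge, the rationality of $\alpha$ and of $\delta$ above these bounds has remained open.

The aim of this paper is to show that both invariants can be irrational.

Our method rests on an idea of Boyer, Galicki and Koll\'ar \cite{bgk}. To construct Einstein metrics on spheres they used the quotients by $\C^*$ of the Brieskorn--Pham singularities
$$
z_0^{a_0}+\dots+z_k^{a_k}=0
\quad\text{with}\quad \textstyle\sum 1/a_j \text{ barely larger than } 1.
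$$
The anticanonical class of such a quotient is so small that all its members are only mildly singular. We put these varieties into families, multiplying two of the monomials by the equation of a divisor on a base $X$. This has the following effects.
\begin{enumerate}
\item[$\bullet$] The degenerate fibers act like a boundary $\Delta$ on $X$.
\item[$\bullet$] The total space is a Fano variety with no boundary.
\item[$\bullet$] Its thresholds are computed by valuations that come from $X$.
\end{enumerate}

\begin{thm}\label{main}
For every sufficiently large $n$ there is an $n$-dimensional Fano variety $V$ with klt singularities such that $\alpha(V)$ and $\delta(V)$ both lie in $\Q(\sqrt5)\setminus\Q$. It carries a K\"ahler--Einstein metric.
\end{thm}

\begin{cor}\label{maincor}
For these varieties, no effective $\Q$-divisor $D\sim_\Q-K_V$ has log canonical threshold $\alpha(V)$. Moreover, $\delta(V)$ is computed by a divisorial valuation whose graded ring is not finitely generated.
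\end{cor}

Thus neither the theorem of Birkar nor that of Liu--Xu--Zhuang extends to all Fano varieties. If a boundary is allowed, the phenomenon occurs already on a surface, with explicit values. Throughout, $\varphi=\frac{1+\sqrt5}2$.

\begin{thm}\label{surface}
There is a del Pezzo surface $X$, with curves $B$ and $C_+$, that has the following property. For rational numbers $0<c\leq\frac13$ and $0<b\leq\frac c{20}$, set $\Delta=\frac{6-c}{10}B+bC_+$. Then $(X,\Delta)$ is a log Fano pair and
$$
\alpha(X,\Delta)=\frac{1+c}{c-\varphi^2b},\qquad
\delta(X,\Delta)=\frac{9(1+c)(2c^2-6bc-3b^2)}{5(2c^3-9bc^2+9\varphi^2b^3)}.
$$
\end{thm}

Some related phenomena were known. Abban and Zhuang found irrational values of the local invariant $\delta_p$ at certain points of cubic surfaces, but these points do not compute $\delta$ \cite{az}. Jin showed that the level $m$ approximations of $\alpha$ on a polarized manifold need not stabilize \cite{jin}. The source of our irrational numbers is the round nef cone of an abelian surface, a device that goes back to Cutkosky \cite{cut}. The difficulty is that the effective cone of a Fano variety is rational polyhedral. The round cone must therefore be hidden on a blow-up, and the exceptional divisor of that blow-up must be shown to beat every other valuation.

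Our examples are singular, and we have not tried to make their dimension small. A smooth Fano variety with irrational $\alpha$ would have $|-K_V|=\emptyset$ by Birkar's theorem, which is expected never to happen. We leave the following open.

\begin{ques}
Is there a smooth Fano variety with irrational $\delta$? Is there a klt del Pezzo surface, without boundary, with irrational $\alpha$?
\end{ques}

\begin{outline}
There are three steps.

The first is to build $X$. We blow up the origin of the Jacobian of $y^2=x^5+1$, divide by a cyclic group of order 10, and contract the image $E$ of the theta divisor to a point $o$. The pseudo-effective threshold of $E$ can be read off on the Jacobian, and it is irrational.

The second step is to show that $E$ computes both invariants. At $o$ this follows from inversion of adjunction, as in the theory of exceptional singularities \cite{prok}. Away from $o$ we apply Nadel vanishing to second order theta functions, in the spirit of \cite{el}.

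The last step trades the boundary for a Brieskorn--Pham fibration. It combines the estimate of \cite{jk,bgk} with an argument of the kind used for products in \cite{cs,zhuang}.
\end{outline}

\section{Thresholds}

\begin{defn}\label{defs}
We work over $\C$. A {\it log Fano pair} is a projective klt pair $(X,\Delta)$, with $\Delta$ an effective $\Q$-divisor, such that $-(K_X+\Delta)$ is ample. If $\Delta=0$ we call $X$ a {\it Fano variety}. A {\it valuation} means a positive rational multiple of $\ord_W$, where $W$ is a prime divisor over $X$. Its log discrepancy is written $A_{X,\Delta}(v)$. The integer $m$ is always sufficiently divisible.

For an ample $\Q$-divisor $L$ on $X$, with $n=\dim X$, set
$$
T_L(v)=\sup\{v(D):0\leq D\sim_\Q L\},\qquad
S_L(v)=\frac1{L^n}\int_0^\infty\vol(L-tv)\,dt .
$$
Let $S_m(v)$ be the largest mean value of $v(s_i)/m$ over the bases $(s_i)$ of $H^0(X,mL)$. Then $S_L(v)=\lim S_m(v)$. For a log Fano pair and $L=-(K_X+\Delta)$,
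$$
\alpha(X,\Delta)=\inf_v\frac{A_{X,\Delta}(v)}{T_L(v)},\qquad
\delta(X,\Delta)=\inf_v\frac{A_{X,\Delta}(v)}{S_L(v)}.
$$
See \cite{bj} for these formulas.
\end{defn}

\begin{say}[Standard facts]\label{facts}
We use the following.
\begin{enumerate}
\item For ample $L$ we have $S_L(v)\leq\frac n{n+1}T_L(v)$ \cite{fujita,bj}.
\item (Inversion of adjunction \cite[17.6]{flips}.) Let $W\subset X$ be a normal prime divisor and $D$ an effective $\Q$-divisor not containing it, with $K_X+W+D$ $\Q$-Cartier. If $(W,\Diff_W(D))$ is klt, then $(X,W+D)$ is plt near $W$.
\item Let $\psi:Y\to X$ be generically finite, with $K_Y+\Delta_Y=\psi^*(K_X+\Delta)$. Then a valuation of $Y$ and its restriction to $X$ have the same log discrepancy \cite[proof of 5.20]{km}.
\end{enumerate}
\end{say}

\begin{say}[Products]\label{prod.say}
Let $(X,\Delta)$ be a log Fano pair, $L=-(K_X+\Delta)$, and $Z$ a Fano variety. Write $A$ for the log discrepancy of $(X\times Z,\Delta\times Z)$. A valuation $w=k\ord_W$ of $X$ gives the valuation $\hat w=k\ord_{W\times Z}$ of $X\times Z$. It satisfies
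$$
A(\hat w)=A_{X,\Delta}(w),\qquad \hat w\bigl(\textstyle\sum s_i\otimes t_i\bigr)=\min_i w(s_i),
$$
where the $s_i$ are sections on $X$ and the $t_i$ are linearly independent sections on $Z$. Conversely, the restriction to $X$ of a valuation of $X\times Z$ is either a valuation or trivial. For trivial $w$ we put $\hat w=0$ and $A(\hat w)=0$.
\end{say}

\begin{lem}\label{prod}
Let $v$ be a valuation of $X\times Z$ with restriction $w$ to $X$, and let $0\leq\lambda<\alpha(Z)$. Then every nonzero $\sigma\in H^0(X,mL)\otimes H^0(Z,-mK_Z)$ satisfies
$$
A(v)-\tfrac\lambda m v(\sigma)\geq A(\hat w)-\tfrac\lambda m\hat w(\sigma).
$$
\end{lem}

Proof. Let $w=k\ord_W$, with $W$ a divisor on a resolution $X'$ of $X$. The center of $v$ on $X'\times Z$ dominates $W$. Near a general point $p\in W$, write $\sigma=h^r\sigma'$, where $h$ is an equation of $W$ and $\sigma'$ is not identically zero on $p\times Z$. Set $D=\frac\lambda m(\sigma'=0)$.

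Since $\lambda<\alpha(Z)$, the restriction of $D$ to $p\times Z$ is klt. Apply (\ref{facts}.2) along a flag of smooth subvarieties from $p$ up to $X'$, passing through $W$. We find that $(X'\times Z,W\times Z+D)$ is plt near $p\times Z$. Hence $A_{X'\times Z}(v)\geq k+\frac\lambda m v(\sigma')$. Now use
$$
A(v)=A_{X'\times Z}(v)+A(\hat w)-k,\qquad v(\sigma)=\hat w(\sigma)+v(\sigma').
$$
If $w$ is trivial, argue in the same way at a general point of $X$.\qed

\section{A del Pezzo surface from a Jacobian}

\begin{say}[The Jacobian]\label{jac}
Let $\Theta$ be the genus 2 curve $y^2=x^5+1$. Embed it in its Jacobian $J$ so that the point at infinity goes to $0$. The maps $(x,y)\mapsto(\zeta x,\pm y)$ with $\zeta^5=1$ form a cyclic group $G$ of order 10, which acts on $J$.

The forms $x\,dx/y$ and $dx/y$ vanish at infinity to orders 0 and 2. Their integrals are linear coordinates $u_1,u_3$ on $J$ near $0$, in which $\Theta$ has the equation
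$$
u_3=\kappa u_1^3+(\text{higher powers of }u_1),\qquad\kappa\neq0 .
$$
A suitable generator $g\in G$ acts by $(u_1,u_3)\mapsto(\xi u_1,\xi^3u_3)$, where $\xi=e^{\pi i/5}$. So $g^5=-1$, and every nontrivial element of $G$ has finitely many fixed points. The endomorphisms $1-g$ and $1-g^2$ have degrees 1 and 5. Hence $0$ is the only point fixed by $G$, and the other 2-torsion points have orbits of size 5.

A $G$-invariant numerical class on $J$ is an invariant Hermitian form, hence diagonal. Write $\Theta\equiv h_1+h_3$, where $h_i$ is a positive multiple of $|u_i|^2$. Then $h_i^2=0$ and $h_1h_3=1$. The class $\gamma_1h_1+\gamma_3h_3$ is pseudo-effective iff it is nef, iff $\gamma_1,\gamma_3\geq0$.

The endomorphism $\varepsilon=g+g^{-1}$ has eigenvalues $\varphi$ and $-\varphi^{-1}$. It satisfies $\varepsilon^2=\varepsilon+1$, so it is an automorphism, and it commutes with $G$. The curves $\Theta_\pm=\varepsilon^{\pm1}(\Theta)$ are $G$-invariant, and
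$$
\Theta_\pm\equiv\varphi^{\mp2}h_1+\varphi^{\pm2}h_3,\qquad
\Theta\cdot\Theta_\pm=3,\qquad \Theta_+\cdot\Theta_-=7,\qquad \Theta_++\Theta_-\equiv3\Theta .
$$
\end{say}

\begin{say}[The blow-up]\label{blowup}
Let $\pi:Y\to J$ be the weighted blow-up of $0$ with weights $(1,3)$, and $\tilde B$ its exceptional curve. Then $K_Y=3\tilde B$ and $\tilde B^2=-\frac13$. The surface $Y$ has one singular point, a quotient singularity of order 3.

Let $\tilde E,\tilde C_\pm$ be the strict transforms of $\Theta,\Theta_\pm$. By the equation in \S\ref{jac}, they meet $\tilde B$ transversally at smooth points of $Y$, and
$$
\tilde E=\pi^*\Theta-3\tilde B,\qquad \tilde C_\pm=\pi^*\Theta_\pm-3\tilde B .
$$
Therefore
$$
\tilde E^2=\tilde C_\pm^2=-1,\quad \tilde E\cdot\tilde B=\tilde C_\pm\cdot\tilde B=1,\quad
\tilde E\cdot\tilde C_\pm=0,\quad \tilde C_+\cdot\tilde C_-=4 .
$$
\end{say}

\begin{say}[The surface $X$]\label{Xdef}
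The group $G$ fixes $\tilde B$ pointwise. The quotient map $q:Y\to\bar Y=Y/G$ ramifies to order 10 along $\tilde B$ and along no other curve. Let $B,E,C_\pm$ be the images of $\tilde B,\tilde E,\tilde C_\pm$. Then
$$
q^*\bigl(K_{\bar Y}+\tfrac35B\bigr)=\pi^*K_J,\qquad E^2=-\tfrac1{10},\qquad B\cdot E=1,\qquad K_{\bar Y}\cdot E=-\tfrac35 .
$$
So $E$ spans a $K$-negative extremal ray. Let $\bar Y\to X$ be its contraction, $o\in X$ the image of $E$, and $\psi:Y\to X$ the composite map. The surface $X$ is projective, klt and $\Q$-factorial. We keep the names $B,C_\pm$ on $X$, and note that $o\notin C_\pm$. Set
$$
H=\tfrac1{10}B,\qquad \Delta_0=6H,\qquad A_0=A_{X,\Delta_0}.
$$
Then
$$
\psi^*H=\tilde B+\tilde E=\pi^*\Theta-2\tilde B,\qquad
\psi^*(K_X+\Delta_0)=\pi^*K_J,\qquad C_++C_-\equiv3H .
$$
In particular $(X,\Delta_0)$ is klt and $A_0(E)=1$.

The divisor $\tilde B+\tilde E$ has degree $\frac23$ on $\tilde B$ and self-intersection $\frac23$. It meets every other curve of $Y$, since $\Theta$ is ample. So $H$ is ample, and $X$ is a del Pezzo surface with $-K_X\equiv6H$. Numerical and $\Q$-linear equivalence therefore agree on $X$.

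Three times any Weil divisor on $Y$ is Cartier. Taking norms, 30 times any Weil divisor on $\bar Y$ is Cartier. This applies to the pull-backs $B+10E$ and $C_+$ of $B$ and $C_+$. By the contraction theorem, $30B$ and $30C_+$ are Cartier on $X$.
\end{say}

\begin{say}[The boundary]\label{bdry}
From now on $0<c\leq\frac13$ and $0<b\leq\frac c{20}$, and
$$
\Delta=(6-c)H+bC_+,\qquad L=-(K_X+\Delta)\equiv cH-bC_+ .
$$
Since $E(H)=1$ and $E(C_+)=0$, we have $A_{X,\Delta}(E)=1+c$.

The class $H-\frac14C_+\equiv\frac1{12}C_++\frac13C_-$ has nonnegative degree on $C_+$ and on $C_-$, so it is nef. Hence $L\equiv(c-4b)H+4b(H-\frac14C_+)$ is ample.
\end{say}

\begin{prop}\label{volume}
We have $T_L(E)=c-\varphi^2b$ and
$$
10L^2=\tfrac23c^2-2bc-b^2,\qquad
10L^2\,S_L(E)=\tfrac{10}{27}c^3-\tfrac53bc^2+\tfrac53\varphi^2b^3 .
$$
Moreover $S_L(E)>c/2$.
\end{prop}

Proof. Pulling back to $Y$ multiplies volumes by 10. The value of $10L^2=(\psi^*L)^2$ follows from \S\ref{blowup}. We have
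$$
\psi^*L-t\tilde E\equiv\pi^*M_t+3(t-t_1)\tilde B,\qquad
M_t=(c-t)\Theta-b\Theta_+,\qquad t_1=\tfrac23c-b .
$$
By \S\ref{jac}, $M_t$ is pseudo-effective iff it is nef, iff $t\leq t_2:=c-\varphi^2b$. Note that $0<t_1<t_2$.

The class $\psi^*L-t\tilde E$ is nef for $t=0$ and for $t=t_1$. So on $[0,t_1]$ its volume is $10L^2-t^2$. For $t\geq t_1$ the second summand is effective and $\pi$-exceptional, so the volume is that of $M_t$. This equals
$$
M_t^2=2\bigl((c-t)^2-3b(c-t)+b^2\bigr)
$$
on $[t_1,t_2]$, and it vanishes for $t\geq t_2$. Thus $T_L(E)=t_2$, and integration gives the formula for $S_L(E)$. Finally, with $r=b/c\leq\frac1{20}$,
$$
\frac{S_L(E)}c\geq\frac59\cdot\frac{2-9r}{2-6r}>\frac12 .\qed
$$

\section{Singularities of divisors on the surface}

We compare all other valuations with $E$, beginning with those centered at $o$.

\begin{lem}\label{at.o}
The pair $(X,\Delta)$ is klt near $o$. If $w$ is a valuation with center $o$ and $D$ is any effective $\Q$-divisor on $X$, then
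$$
\frac{w(D)}{A_{X,\Delta}(w)}\leq\frac{E(D)}{1+c}.
$$
The same inequality holds with $T_M(w),T_M(E)$ or $S_M(w),S_M(E)$ in the numerators, for any ample $\Q$-divisor $M$.
\end{lem}

Proof. Near $o$ we have $\Delta\leq\Delta_0$, which gives the first claim.

The cover $\tilde E\to E\cong\PP^1$ is branched over three points $p_{10},p_5,p_2$, with indices $10,5,2$, and $B|_E=p_{10}$. Since $K_Y+\tilde E=q^*(K_{\bar Y}+E+\frac9{10}B)$, the Hurwitz formula gives
$$
\Diff_E\bigl(\tfrac{6-c}{10}B\bigr)=\tfrac{6-c}{10}\,p_{10}+\tfrac45\,p_5+\tfrac12\,p_2 .
$$
We may assume that $E(D)>0$. Let $\lambda=(1+c)/E(D)$ and let $R$ be the strict transform of $D$ on $\bar Y$. Near $E$, the pull-back of $K_X+\Delta+\lambda D$ is
$$
K_{\bar Y}+E+\tfrac{6-c}{10}B+\lambda R,\qquad\text{and}\qquad \lambda R\cdot E=\tfrac{1+c}{10}.
$$
Adding $\frac{1+c}{10}$ to any coefficient of the different leaves it below 1. By (\ref{facts}.2), the pair on $\bar Y$ is plt near $E$. So $(X,\Delta+\lambda D)$ is lc at $o$, which is the asserted inequality.

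For the last claim, apply it to the divisors that define $T_M$ and $S_m$.\qed

\medskip
For the remaining valuations we work on $J$. Let $\mathfrak m$ be the ideal sheaf of $0\in J$.

\begin{lem}\label{nadel}
Let $R\equiv\Theta$ be an effective $G$-invariant $\Q$-divisor on $J$ whose support does not contain $\Theta$. Then every valuation $v$ of $J$ satisfies
$$
2v(R)\leq A_J(v)+v(\mathfrak m).
$$
\end{lem}

Proof. We first show that the coefficients of $R$ are at most $\frac12$. Let $\Gamma$ be the $G$-orbit of a component with coefficient $s$, and write $\Gamma\equiv\gamma_1h_1+\gamma_3h_3$. Then $\gamma_i\geq0$ and $s\gamma_i\leq1$. The numbers
$$
\gamma_1+\gamma_3=\Gamma\cdot\Theta,\qquad \gamma_1\gamma_3=\tfrac12\Gamma^2,\qquad
\varphi^2\gamma_1+\varphi^{-2}\gamma_3=\Gamma\cdot\Theta_+
$$
are integers. The first and the third show that neither $\gamma_i$ is zero. If both $\gamma_i$ were less than 2, the first two would force $\gamma_1=\gamma_3=1$. Then $\Gamma=\Theta+p$ for a unique $p\in J$. This point would be fixed by $G$, so $\Gamma=\Theta$, which is excluded. Hence $s\leq\frac12$.

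Fix a rational number $0<\lambda<2$. The multiplier ideal $\mathcal J$ of $\lambda R$ now defines a finite $G$-invariant scheme $Q$. By Nadel vanishing \cite[9.4.8]{laz}, the map
$$
H^0(J,\OO(2\Theta))\to H^0(Q,\OO(2\Theta)|_Q)
$$
is onto. The space on the left has dimension 4, has no base points, and consists of even functions. So $-1$ acts trivially on the space on the right.

It follows that $Q$ is supported at 2-torsion points. As $Q$ has length at most 4, it contains no orbit of size 5, so it is supported at $0$. Dividing by a section that is nonzero at $0$, we see that $-1$ acts trivially on $\OO_Q$. The odd functions $u_1,u_3$ therefore lie in $\mathcal J$, that is, $\mathfrak m\subset\mathcal J$. Thus $v(\mathfrak m)\geq v(\mathcal J)>\lambda v(R)-A_J(v)$. Let $\lambda\to2$.\qed

\begin{prop}\label{away}
If the center of a valuation $w$ of $X$ is not $o$, then $T_H(w)\leq\frac12A_0(w)$. Consequently
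$$
A_{X,\Delta}(w)\geq\bigl(1-\tfrac32b\bigr)A_0(w),\qquad
T_L(w)\leq\tfrac c2A_0(w),\qquad w(\Delta)\leq3A_0(w).
$$
\end{prop}

Proof. Extend $w$ to a valuation $v$ of $J$. Then $A_J(v)=A_0(w)$ by (\ref{facts}.3), and $v(\tilde E)=0$. Put $r=v(\tilde B)$. If the center of $v$ on $J$ is $0$, then $r=\min\{v(u_1),\frac13v(u_3)\}$. Otherwise $r=v(\mathfrak m)=0$. In both cases
$$
v(\Theta)=3r,\qquad v(\mathfrak m)\leq3r,\qquad A_J(v)\geq4r .
$$

Let $D\equiv H$ be effective. Write $\pi_*\psi^*D=t\Theta+R$, where $R$ does not contain $\Theta$. Then $0\leq t\leq1$, the divisor $R\equiv(1-t)\Theta$ is $G$-invariant, and $\psi^*D=\pi^*(t\Theta+R)-2\tilde B$. Lemma~\ref{nadel} gives $2v(R)\leq(1-t)(A_J(v)+3r)$. Therefore
$$
2w(D)=6tr+2v(R)-4r\leq(1-t)A_J(v)+(3t-1)r\leq A_J(v).
$$
This proves the first claim.

For the others, note that $A_{X,\Delta}(w)=A_0(w)+c\,w(H)-b\,w(C_+)$. The classes $3H-C_+$, $cH-L$ and $6H-\Delta$ are effective. So $w(C_+)$, $T_L(w)$ and $w(\Delta)$ are at most $3T_H(w)$, $cT_H(w)$ and $6T_H(w)$ respectively.\qed

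\begin{say}[Proof of Theorem~\ref{surface}]
By \S\ref{bdry}, Lemma~\ref{at.o} and Proposition~\ref{away}, $(X,\Delta)$ is a log Fano pair. By Lemma~\ref{at.o}, no valuation centered at $o$ has a smaller ratio $A/T$ or $A/S$ than $E$. By Proposition~\ref{volume},
$$
\frac{1+c}{T_L(E)}<\frac{1.6}c,\qquad \frac{1+c}{S_L(E)}<\frac{2.7}c .
$$
Any other valuation $w$ satisfies, by Proposition~\ref{away} and (\ref{facts}.1),
$$
\frac{A_{X,\Delta}(w)}{T_L(w)}\geq\frac{2-3b}c>\frac{1.9}c,\qquad
\frac{A_{X,\Delta}(w)}{S_L(w)}>\frac32\cdot\frac{1.9}c>\frac{2.8}c .
$$
So $E$ computes both invariants, and Proposition~\ref{volume} gives their values.\qed
\end{say}

\section{Brieskorn--Pham fibrations}

For a sequence $\bfa=(a_0,\dots,a_k)$ set
$$
d=\operatorname{lcm}(a_j),\qquad d_j=d/a_j,\qquad \eta=\textstyle\sum 1/a_j-1 .
$$
Let $Y(\bfa)=(\sum z_j^{a_j}=0)\subset\C^{k+1}$. The group $\C^*$ acts on it with weights $d_j$. Let $Z(\bfa)$ be the quotient of $Y(\bfa)\setminus\{0\}$.

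\begin{prop}\label{bp}
Assume that $k\geq3$, that $\eta>0$, and that every exponent occurs at least twice. Then $Z(\bfa)$ is a Fano variety and
$$
\alpha(Z(\bfa))\geq\frac1{\eta\cdot\max a_j^2}.
$$
\end{prop}

Proof. A nontrivial element of $\C^*$ moves at least two coordinates, so the action is free in codimension 1. Hence $Z(\bfa)$ has quotient singularities and no branch divisor. Sections of $-mK$ are given by the polynomials $P$ of weighted degree $md\eta$ \cite[Prop.~13]{bgk}. By \cite[Prop.~11]{jk} and \cite[Prop.~27]{bgk}, if $P$ is not identically zero on $Y(\bfa)$, then $|P|^{-s}$ is locally $L^2$ on $Y(\bfa)\setminus\{0\}$ whenever
$$
s\cdot d\cdot\deg P<\min_{i,j}d_id_j .
$$
With $s=\lambda/m$, this holds for $\lambda<1/(\eta\max a_j^2)$.\qed

\begin{say}[The fiber]\label{fiber}
Let $N\geq6$ be even. Let $\bfa$ be the sequence of length $2N$ in which
$$
2N-2,\qquad 2N,\qquad 2N+2
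$$
occur $\frac N2$, $N-1$ and $\frac N2+1$ times respectively. Order it so that $a_0=a_1=2N$. Then
$$
d=2N(N^2-1),\qquad
\eta=\frac14\Bigl(\frac1{N-1}-\frac2N+\frac1{N+1}\Bigr)=\frac1d .
$$
Let $\mu_{2N}$ act by scalars on $(z_0,z_1)$, and set $Z=Z(\bfa)/\mu_{2N}$. Every nontrivial element of $\C^*\times\mu_{2N}$ still moves at least two coordinates. So $Z(\bfa)\to Z$ is \'etale in codimension 1, and $Z$ is a Fano variety with
$$
\alpha(Z)\geq\alpha(Z(\bfa))\geq\frac{N(N-1)}{2(N+1)}>\frac N2-1 .
$$

For an exponent vector $\bfe$ put $u(\bfe)=(e_0+e_1)/2N$. Let $\mathcal M_m$ be the set of those $\bfe$ for which $z^{\bfe}$ has weighted degree $m$, $u(\bfe)$ is an integer, and $e_2<a_2$. Let $\Omega$ be the residue form of $Y(\bfa)$. Then the $z^{\bfe}\Omega^{-m}$ with $\bfe\in\mathcal M_m$ form a basis of $H^0(Z,-mK_Z)$. Set
$$
y(\bfe)=m\eta-u(\bfe)=\eta\textstyle\sum_{j\geq2}d_je_j\in[0,m\eta].
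$$
As $m\to\infty$, the points $(d_je_j/m)_{j\neq2}$ become equidistributed in a simplex with $2N-1$ vertices. So the distribution of $y(\bfe)/m$ tends to the probability measure $\nu$ on $[0,\eta]$ with density proportional to $y^{2N-4}(\eta-y)$. Its moments are rational.
\end{say}

\begin{say}[The total space]\label{total}
Let $F$ be an effective Cartier divisor on $X$. Consider the sheaf of algebras
$$
\mathcal A=\bigoplus_m\bigoplus_{\bfe\in\mathcal M_m}\OO_X(u(\bfe)F)\,z^{\bfe},
$$
with the multiplication of the coordinate ring of $Y(\bfa)$. Let $p:V\to X$ be its relative Proj. Over $X\setminus F$ this is the product with $Z$, so $V$ and $X\times Z$ have the same valuations.

Let $U\subset X$ be an open set on which $F=(f=0)$. Formally put $\tilde z_i=f^{-1/2N}z_i$ for $i=0,1$. Then $\mathcal A|_U$ is the ring of $\mu_{2N}$-invariants of the hypersurface
$$
f\cdot(\tilde z_0^{2N}+\tilde z_1^{2N})+\textstyle\sum_{j\geq2}z_j^{a_j}=0
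\qquad\text{in}\quad U\times\C^{2N}.
$$
This hypersurface is flat over $U$ with normal Gorenstein fibers. Outside $U\times0$, the group $\C^*\times\mu_{2N}$ acts on it with finite stabilizers, and freely in codimension 1. The quotient is $p^{-1}(U)$. So $V$ is normal of dimension $2N$, and $K_V$ is $\Q$-Cartier.

The relative residue form of the hypersurface is $f^{-1/N}\Omega$. Hence, over $U$, the sections of $-mK_V$ are the sums of terms
$$
s_{\bfe}\,f^{\,m/N-u(\bfe)}\,z^{\bfe}\,\Omega^{-m},\qquad s_{\bfe}\in H^0(U,-mK_X),\quad\bfe\in\mathcal M_m .
$$
Put
$$
\Delta=\bigl(\tfrac1N-\eta\bigr)F,\qquad L=-(K_X+\Delta),\qquad L_y=L-yF .
$$
We obtain
\begin{equation}\label{sections}
H^0(V,-mK_V)=\bigoplus_{\bfe\in\mathcal M_m}H^0(X,mL-y(\bfe)F)\,z^{\bfe}\Omega^{-m}.
\end{equation}
This is a subspace of $H^0(X,mL)\otimes H^0(Z,-mK_Z)$.

The sections $z_j^{a_j}$ define a finite map from $V$ to the projective bundle of quotients of $\OO_X(F)^{2}\oplus\OO_X^{2N-2}$. The class $-K_V$ is the pull-back of $\eta\,\OO(1)+L_\eta$. So $-K_V$ is ample if both $L_\eta$ and $L_\eta+\eta F=L$ are ample.
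\end{say}

We write $A_V,T_V,S_V$ for the invariants of $V$, taken with respect to $-K_V$.

\begin{thm}\label{transfer}
In the setting of \S\ref{total}, assume that $(X,\Delta)$ is a log Fano pair, that $L_\eta$ is ample, and that $1<\alpha(X,\Delta)<\alpha(Z)$. Then the following hold.
\begin{enumerate}
\item $V$ is a Fano variety and $\alpha(V)=\alpha(X,\Delta)$.
\item Every valuation $w$ of $X$ satisfies $A_V(\hat w)=A_{X,\Delta}(w)$, $T_V(\hat w)=T_L(w)$ and
$$
S_V(\hat w)=\frac{\int\bigl(S_{L_y}(w)+y\,w(F)\bigr)L_y^2\,d\nu(y)}{\int L_y^2\,d\nu(y)} .
$$
\item If $\inf_wA_{X,\Delta}(w)/S_V(\hat w)$ is less than $\alpha(Z)$, then it equals $\delta(V)$.
\end{enumerate}
\end{thm}

Proof. Let $v$ be a valuation of $V$, with restriction $w$ to $X$, and let $\sigma$ be a nonzero section of $-mK_V$. Write $v_V(\sigma)$ for its order as a section on $V$. Write $v(\sigma)$ for its order as a section on $X\times Z$, via (\ref{sections}), and let $A$ be as in \S\ref{prod.say}. The two sections are inverse to the same rational pluricanonical form, so
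$$
A_V(v)-\tfrac1m v_V(\sigma)=A(v)-\tfrac1m v(\sigma).
$$
We can choose $\sigma$ with $v_V(\sigma)=0$. For this choice, $A(v)-A_V(v)=\frac1m v(\sigma)$. Hence the difference $\epsilon(v):=A(v)-A_V(v)$ is nonnegative.

For $1\leq\lambda<\alpha(Z)$ and any $\sigma$, Lemma~\ref{prod} now gives
\begin{equation}\label{key}
\begin{aligned}
A_V(v)-\tfrac\lambda m v_V(\sigma)&=A(v)-\tfrac\lambda m v(\sigma)+(\lambda-1)\epsilon(v)\\
&\geq A(\hat w)-\tfrac\lambda m\hat w(\sigma).
\end{aligned}
\end{equation}

Take $\lambda=\alpha(X,\Delta)$. Then the right hand side is nonnegative. By Lemma~\ref{prod} we also have $\frac1m v(\sigma)\leq A(v)/\lambda$ for every $\sigma$. So $A_V(v)\geq(1-1/\lambda)A(v)>0$. Thus $V$ is klt, and (\ref{key}) shows that $\alpha(V)\geq\alpha(X,\Delta)$.

The monomial $z_0^{m/d_0}$ has $y=0$, so the corresponding summand of (\ref{sections}) is all of $H^0(X,mL)$. It contains a section with $\hat w(\sigma)=0$. Hence $\epsilon(\hat w)=0$ and $\hat w_V(\sigma)=\hat w(\sigma)$ for all $\sigma$. It follows that $A_V(\hat w)=A_{X,\Delta}(w)$ and $T_V(\hat w)=T_L(w)$. This proves (1).

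The filtration by $\hat w$ respects the direct sum (\ref{sections}). So the space of sections with $\hat w(\sigma)\geq mt$ has dimension
$$
\sum_{\bfe\in\mathcal M_m}\dim\bigl\{s\in H^0(X,mL-y(\bfe)F):w(s)+y(\bfe)w(F)\geq mt\bigr\}.
$$
Each term is a nonincreasing function of $y(\bfe)$. Bound the sum from both sides using a fine partition of $[0,\eta]$, and use the continuity of the volume. We find that $\vol(-K_V-t\hat w)$ is a fixed multiple of
$$
\int\vol\bigl(L_y-\max\{t-y\,w(F),0\}\,w\bigr)\,d\nu(y).
$$
Integration in $t$ completes the proof of (2).

Finally let $\lambda$ be the infimum in (3). Then $\lambda\geq\alpha(V)>1$ and $\lambda\geq\delta(V)$. Average (\ref{key}) over a basis that computes $S_m(v)$. This gives
$$
A_V(v)-\lambda S_m(v)\geq A(\hat w)-\lambda S_m(\hat w).
$$
The right hand side has a nonnegative limit, so $\delta(V)\geq\lambda$.\qed

\section{Numerical examples}

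\begin{exmp}\label{example}
Take
$$
N=6000,\qquad F=3450B+60C_+ .
$$
By \S\ref{Xdef}, $F$ is Cartier. By \S\ref{fiber}, $\alpha(Z)>2999$. For $0\leq y\leq\eta$ put $\rho_y=1-N(\eta-y)$. Then $1-10^{-7}<\rho_y\leq1$, and
$$
L_y=-\bigl(K_X+(6-c_y)H+b_yC_+\bigr),\qquad
c_y=6-\tfrac{23}4\rho_y,\qquad b_y=\tfrac1{100}\rho_y .
$$
So $\frac14\leq c_y<0.251$ and $0<b_y\leq0.01$, and all these parameters lie in the range of \S\ref{bdry}. The boundary $\Delta$ of \S\ref{total} corresponds to $y=0$. Theorems~\ref{surface} and~\ref{transfer} show that $V$ is a Fano variety of dimension $12000$ with
$$
\alpha(V)=\frac{1+c_0}{c_0-\varphi^2b_0}\approx5.58 .
$$
This number is irrational.

Next we show that $\hat E$ computes $\delta(V)$. By (\ref{transfer}.2) and Proposition~\ref{volume}, $S_V(\hat E)>\frac18$. Hence
$$
\lambda:=\frac{1+c_0}{S_V(\hat E)}<11 .
$$
Let $w$ be a valuation of $X$. If its center is $o$, apply Lemma~\ref{at.o} with $M=L_y$ and with $D=F$. Together with (\ref{transfer}.2), this gives $A_{X,\Delta}(w)/S_V(\hat w)\geq\lambda$.

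Otherwise, (\ref{facts}.1) and Proposition~\ref{away} give
$$
S_{L_y}(w)\leq\tfrac13c_yA_0(w),\qquad
y\,w(F)\leq\frac{N\eta}{1-N\eta}\,w(\Delta)\leq10^{-6}A_0(w).
$$
So $S_V(\hat w)\leq0.084\,A_0(w)$, while $A_{X,\Delta}(w)\geq0.985\,A_0(w)$. The ratio exceeds 11. By (\ref{transfer}.3), $\delta(V)=\lambda$.

It remains to see that $S_V(\hat E)$ is irrational. The numbers $c_y$ and $b_y$ are affine functions of $y$ with rational coefficients, and $\nu$ has rational moments. By Proposition~\ref{volume}, the denominator in (\ref{transfer}.2) is rational, and the numerator is a rational number plus
$$
\tfrac16\varphi^2\int b_y^3\,d\nu(y).
$$
The last integral is a positive rational number. Thus $\delta(V)\in\Q(\sqrt5)\setminus\Q$.
\end{exmp}

\begin{exmp}\label{alldim}
Take the sequence of \S\ref{fiber} for an even number $N'\geq92$. For some $0\leq j\leq3$, replace $j$ of the exponents $2N'+2$ by two copies of $4N'+4$ each. This does not change $\eta$. By Proposition~\ref{bp}, the resulting Fano variety $Z'$ has dimension $2N'-2+j$ and
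$$
\alpha(Z')\geq\frac{N'(N'-1)}{8(N'+1)}>11 .
$$
Every dimension from 182 on occurs.

Let $V$ be as in Example~\ref{example}. A valuation of $V$ and the induced valuation of $V\times Z'$ have the same $A$, $T$ and $S$. Apply Lemma~\ref{prod} to $V\times Z'$, to single sections for $\alpha$ and to bases for $\delta$. Since $\alpha(Z')>\delta(V)$, we get
$$
\alpha(V\times Z')=\alpha(V),\qquad\delta(V\times Z')=\delta(V).
$$
\end{exmp}

\begin{say}[Proof of Theorem~\ref{main} and Corollary~\ref{maincor}]
Example~\ref{alldim} gives irrational $\alpha$ and $\delta$ in every dimension $n\geq12182$. Since $\alpha>1$, these varieties are K\"ahler--Einstein by Tian's criterion, in the form valid for klt singularities \cite{bbegz}.

The log canonical threshold of a $\Q$-divisor is rational, so it never equals $\alpha$. The valuation induced by $E$ computes $\delta$, and its invariant $T=c_0-\varphi^2b_0$ is irrational. If its graded ring were finitely generated, $T$ would be attained on a generator and would be rational.\qed
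\end{say}

\end{document}
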